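\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage{mdframed,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Coin}{\mathsf{Coin}}
\newcommand{\Step}{\mathsf{Step}}
\newcommand{\Charge}{\mathsf{Charge}}
\DeclareMathOperator{\poly}{poly}
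\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Real}{Re}

\title{Adversarial Robustness Is Free for All Frequency Moments\\ on Insertion-Deletion Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the space needed to estimate every frequency moment on an insertion-deletion (turnstile) stream chosen by an adaptive adversary. For each fixed $p\ge0$, a $(1+\eps)$-approximation to $F_p$ can be maintained over $\poly(n)$ adaptive updates in
\[\eps^{-2}\cdot n^{\max\{0,\,1-2/p\}}\cdot\polylog(n)\]
bits. This matches the non-adaptive lower bounds in $n$ and $\eps$ simultaneously, which was previously known only for $p=2$. In particular, $\tO(\eps^{-2})$ bits suffice for distinct elements and for the $L_1$ norm. We obtain the same bound for entropy and for sums of losses of negative type.

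All of these results follow from one transfer theorem. Suppose a statistic has a bounded estimator, and a copy of the estimator that is started in the middle of a \emph{fixed} stream can be trained to predict the statistic, with regret constant $\kappa$ on average over its seed. Then $\tO(\sqrt\kappa/\eps^2)$ copies track the statistic to additive error $\eps$ on \emph{adaptive} streams.
\end{abstract}

\section{Introduction}
A turnstile stream is a sequence of $m$ updates $(a_t,\Delta_t)$, each of which adds the integer $\Delta_t$ to coordinate $a_t$ of a vector $\bx\in\Z^n$ that starts at zero. We assume throughout that $m$ and $|\Delta_t|$ are at most $\poly(n)$, and $\tO(\cdot)$ hides powers of $\log n$. The basic statistics of such a stream are the frequency moments $F_p(\bx)=\sum_i|x_i|^p$ for $p>0$ and the number $F_0(\bx)$ of nonzero coordinates~\cite{AMS99}.

When the stream is fixed in advance, the cost of a $(1+\eps)$-approximation is known. Until it reaches the cost of storing $\bx$, it is $\tilde\Theta(\eps^{-2})$ bits for $p\le2$~\cite{AMS99,Woo04,Ind06,KNW10a,KNW10b} and $\tilde\Theta(\eps^{-2}n^{1-2/p})$ bits for $p>2$~\cite{IW05,Gan12,Gan15,WZ21b}. The analyses of these algorithms need the stream to be independent of the algorithm's random bits. They give no guarantee once the source of the stream reacts to the estimates.

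\paragraph{Adversarial robustness.}
Streams with such feedback are modeled as a game. An adversary of unlimited computational power picks each update after seeing all earlier outputs, but it does not see the memory of the algorithm. The algorithm may draw fresh random bits at any time and pays for those that it stores.

\begin{definition}[\cite{BJWY22}]
A streaming algorithm is \emph{adversarially robust} if, against every adversary, all of its outputs meet the required accuracy with probability at least $1-1/\poly(n)$.
\end{definition}

There are problems for which robustness costs exponentially more space~\cite{KMNS21}. For a survey of the area, see~\cite{WZ26}.

\paragraph{Insertion-only streams.}
Without deletions, $F_p$ changes by a factor of $1+\eps$ only $O(\eps^{-1}\log n)$ times. The first general transformations paid a factor of this number~\cite{BJWY22} or of its square root~\cite{HKMMS20}. Woodruff and Zhou~\cite{WZ21a} removed the loss in $\eps$ and matched the non-adaptive bounds up to logarithmic factors, for $p\le2$ and for integer $p>2$.

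\paragraph{Insertion-deletion streams.}
With deletions, these transformations and their refinements~\cite{BEO22} lose a polynomial in $m$, and every linear sketch of sublinear dimension can be broken~\cite{HW13,GLWYZ25}. Gribelyuk, Lin, Woodruff, Yu, and Zhou~\cite{GLWYZ26a} showed that $\poly(\eps^{-1},\log n)$ bits nevertheless suffice for $F_2$. Their algorithm starts new sketches in the middle of the stream and uses older sketches to train them. For the other moments they obtained a $2^{O(C)}$-approximation with an overhead of $n^{1/C}$. The same authors later reached $\poly(\eps^{-1},\log n)$ bits for all $p\le2$, by kernel regression over a stored list of queries~\cite{GLWYZ26b}. Most recently, together with Lyu and Majid, they obtained the optimal bound $\tO(\eps^{-2})$ for $F_2$~\cite{GLLMWYZ26}. To our knowledge, $p=2$ is the only moment for which the literature answers the following question.

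\begin{mdframed}
\begin{question}\label{q:main}
Is the space complexity of $F_p$ estimation on turnstile streams, as a function of both $n$ and $\eps$, the same for adaptive and non-adaptive inputs up to polylogarithmic factors?
\end{question}
\end{mdframed}

\subsection{Our Contributions}
We answer Question~\ref{q:main} positively for every $p$.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Fix a real number $p\ge0$. For every $\eps\in(0,1/2)$, there is an adversarially robust turnstile algorithm that outputs a $(1+\eps)$-approximation to $F_p$ at all times. It uses $\tO(\eps^{-2})$ bits of space if $p\le2$, and $\tO(\eps^{-2}n^{1-2/p})$ bits if $p>2$.
\end{restatable}

Together with the non-adaptive lower bounds and the option of storing $\bx$, this shows that the robust complexity is $\tilde\Theta(\min\{n,\eps^{-2}\})$ for $p\le 2$ and $\tilde\Theta(\min\{n,\eps^{-2}n^{1-2/p}\})$ for $p>2$. The algorithms run in polynomial time, and they use neither a random oracle nor a cryptographic assumption. We do not optimize the logarithmic factors. For $p>2$ their exponent depends on $p$.

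The case $p\le2$ extends to a large family of statistics. An even function $g:\Z\to\R_{\ge0}$ with $g(0)=0$ has \emph{negative type} if $e^{-tg}$ is positive definite on $\Z$ for every $t>0$. We call $g$ \emph{tame} if, on polynomially bounded arguments, its nonzero values lie in $[1/\poly(n),\poly(n)]$ and can be computed to polynomial precision in $\poly(n)$ time and $\polylog(n)$ space.

\begin{restatable}{theorem}{thmneg}\label{thm:neg}
For every tame function $g$ of negative type and every $\eps\in(0,1/2)$, there is an adversarially robust turnstile algorithm that outputs a $(1+\eps)$-approximation to $\sum_ig(x_i)$ at all times and uses $\tO(\eps^{-2})$ bits of space.
\end{restatable}

This covers concave functions of $|x_i|$ and the Bernstein losses studied in~\cite{GLWYZ26a,GLWYZ26b}. It also gives the entropy to additive error $\eps$ in $\tO(\eps^{-2})$ bits.

Both theorems come from a transfer theorem whose hypothesis mentions only fixed streams.

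\begin{definition}[Learnable estimator]\label{def:learn}
Let $\mathbf0\in\calK\subseteq\Z^n$ and $f:\calK\to\R$. An \emph{$(S,\kappa,\gamma)$-learnable estimator} for $f$ consists of a distribution over seeds $r$ and the two streaming procedures below. Both are deterministic given $r$. Sampling and storing $r$ and running the procedures takes $S$ bits.
\begin{enumerate}
\item The \emph{direct estimator} sees the whole stream and maintains a value $Y_r(\bx)\in[-1,1]$ with $|\E_rY_r(\bx)-f(\bx)|\le\gamma$ for all $\bx\in\calK$.
\item The \emph{learner} is started when the frequency vector is an unknown $\bz\in\calK$, and it sees only later updates. Whenever the current vector is in $\calK$, its state determines a prediction $y\in[-1,1]$, and it can be given a \emph{step} $s\in[-1,1]$. For every fixed stream and all fixed steps $s_1,s_2,\ldots$, given at vectors $\bx_1,\bx_2,\ldots\in\calK$, the predictions $y_t$ just before the steps satisfy
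\begin{equation}\label{eq:regret}
\E_r\sum_ts_t\bigl(f(\bx_t)-y_t\bigr)\le\kappa+\sum_ts_t^2+\gamma\sum_t|s_t|.
\end{equation}
\end{enumerate}
\end{definition}

A positive step asks the learner to predict more. Inequality~\eqref{eq:regret} implies that the average prediction can be corrected for an error of $\eps\gg\gamma$ only $O(\kappa/\eps^2)$ times.

\begin{restatable}{theorem}{thmtransfer}\label{thm:transfer}
Let $1\le\kappa,\eps^{-1}\le\poly(n)$, and let $f:\calK\to\R$ have an $(S,\kappa,\gamma)$-learnable estimator with $\gamma\le c\eps/\log n$ for a sufficiently small constant $c>0$. Then an adversarially robust turnstile algorithm can answer $\poly(n)$ queries for $f(\bx)$, made at adaptively chosen times when $\bx\in\calK$, with additive error $\eps$ in $\tO(S\sqrt\kappa/\eps^2)$ bits of space.
\end{restatable}

For constant $\kappa$, this is essentially the space needed to answer one query by averaging direct estimators.

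\subsection{Technical Overview}
As in~\cite{GLWYZ26a}, write $\bx=\bz+\bq$, where $\bz$ arrived before a sketch was started and $\bq$ arrived afterwards. The new sketch sees only $\bq$ and must learn the effect of $\bz$ from an older one.

\subsubsection{The transfer theorem}
We keep $O(\log n)$ levels, each with a panel of $R$ seeds. Neighboring levels are compared by noisy tests. When two levels disagree they move toward each other, and the one farther from the output moves half as much. This coupled correction, and the idea of attaching a trainable weight to every sample, are taken from the mechanism for adaptive data analysis in~\cite{GLLMWYZ26}. We add a nonlinear learner to every seed, and we replace worn-out panels inside the same chain. A single inequality then accounts for training, leakage, and replacement.

Training a new panel takes about $\kappa/\eps^2$ corrections. A panel of $R\approx\sqrt\kappa/\eps^2$ seeds can take part in that many corrections while the likelihood of the transcript depends on each seed by only a constant factor. This is much too weak to keep the panel's average within $\eps$ of its expectation. However, let $L$ be the likelihood ratio of the transcript when a seed is replaced by an independent copy. Multiplying the seed's predictions by $L$ removes, in expectation, all dependence between that seed and the stream. The algorithm does not know $L$, but the trainable weight competes with every fixed multiplier in $[0,2]$. Hence a regret bound for fixed streams, which holds only on average over the seed, is enough.

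\subsubsection{Small moments}
A learner that stores a sketch of each of its $\eps^{-2}$ mistakes is too large for an optimal algorithm. We use instead the identity $e^{-tF_p(\bx)}=\E\,e^{\ii\langle\theta,\bx\rangle}$, valid for a suitable random vector $\theta$. It underlies the log-cosine estimator of~\cite{KNW10a}, random Fourier features~\cite{RR07}, and the sketches of Pettie and Wang~\cite{PW25}. Since $e^{\ii\langle\theta,\bx\rangle}=e^{\ii\langle\theta,\bz\rangle}e^{\ii\langle\theta,\bq\rangle}$, a new seed is missing only one point of the unit circle. Gradient ascent competes with that point in $O(\log n)$ bits, with $\kappa=1$.

\subsubsection{Large moments}
Let $p>2$ and $V=n^{1-2/p}$, and normalize so that $\|\bx\|_p\le1$. Now any learner makes about $\eps^{-p}$ mistakes. Indeed, $\bz$ may have $\eps^{-p}$ coordinates equal to $\pm\eps$, and adding $1$ to any of them makes $F_p$ depend on its sign. So the best possible regret constant is $\kappa\approx\eps^{2-p}$, and Theorem~\ref{thm:transfer} loses a factor of $\eps^{1-p/2}$.

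We recover this factor by treating magnitudes separately, in the spirit of~\cite{IW05}. The contribution of coordinates of magnitude $\lambda$ has a bounded estimator with only $V\lambda^{p-2}$ buckets. For $\lambda\le\sqrt\eps$ this saving cancels the loss. For $\lambda\ge\sqrt\eps$ we use the robust $F_2$ algorithm to find every coordinate within $O(\eps)$, and then correct the first-order error with one inner product. The remaining error is $\eps^2/\lambda^2\le\eps$. The two ranges meet at $\sqrt\eps$.

Most of the work is in the range $\lambda\le\sqrt\eps$. We write $|y|^p$ as a mixture of high powers of sines. This resembles the harmonic decomposition of~\cite{Wan25}, and the high power makes almost all buckets contribute nothing. We remove the bias due to collisions by Chebyshev interpolation in the sampling rate, a device used for entropy in~\cite{HNO08}. The learner has a Euclidean part for the few buckets in which $\bq$ is large, and a multiplicative-weights part for the few unknown buckets in which $\bz$ is large.

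\section{From Learnable Estimators to Robust Algorithms}\label{sec:transfer}
This section proves Theorem~\ref{thm:transfer}. We use two standard regret bounds.

\begin{fact}[\cite{Zin03,KW97}]\label{fact:online}
Let $g_1,g_2,\ldots\in\R^d$.
\begin{enumerate}
\item[(a)] Let $D$ be closed and convex, let $w_1\in D$, and let $w_{t+1}$ be the Euclidean projection of $w_t+g_t$ onto $D$. Then $\sum_t\langle g_t,u-w_t\rangle\le\frac12\|u-w_1\|_2^2+\frac12\sum_t\|g_t\|_2^2$ for all $u\in D$.
\item[(b)] Let $w_t$ be the average of points $v_1,\ldots,v_N$ with weights proportional to $\exp(\sum_{t'<t}\langle g_{t'},v_j\rangle)$. If $|\langle g_t,v_j\rangle|\le|s_t|$ for all $t$ and $j$, then $\sum_t\langle g_t,u-w_t\rangle\le\ln N+\frac12\sum_ts_t^2$ for all $u$ in the convex hull of the points.
\end{enumerate}
\end{fact}

We assume that $n$ is large. A quantity is \emph{negligible} if it can be made smaller than any prescribed inverse polynomial in $n$ by the choice of constants. We describe all algorithms over the reals. Storing reals with $O(\log n)$ bits adds a negligible amount per step to the bounds of Fact~\ref{fact:online}, and rounding the bias of each coin changes the law of an execution negligibly.

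\paragraph{Algorithm description.}
The parameters are
\begin{gather*}
H=\lceil C_1\log n\rceil,\qquad\alpha=\frac\eps{6H},\qquad\eta=\frac\alpha{20},\qquad J=\Bigl\lceil\log_2\frac{2\kappa}{\alpha^2}\Bigr\rceil,\qquad Q=\Bigl\lceil\frac{1200\kappa}{\alpha^2}\Bigr\rceil,\\
W_0=4000,\qquad\Lambda=\lceil C_2\log n\rceil,\qquad R=\Bigl\lceil\frac{C_3\Lambda^2\sqrt\kappa}{\alpha^2}\Bigr\rceil,
\end{gather*}
where $C_1,C_2,C_3$ are large constants chosen in this order. A query is answered by binary search on $[-2,2]$, using $\lceil\log_2(4/\alpha)\rceil$ \emph{comparisons}. Let $T=\poly(n)$ bound the total number of comparisons. We choose $C_1$ so that $H>J$ and $2^H\ge T$, and the constant $c$ of the theorem so that $\gamma\le\alpha/20$.

Each level $i\in\{0,\ldots,H\}$ holds a \emph{panel} of $R$ independent seeds. At levels $i\le J$ each seed runs the direct estimator, and at levels $i>J$ it runs the learner. Let $y_{i,j}$ be the current value or prediction of seed $j$. The seed also has a multiplier $\mu_{i,j}\in[0,2]$, initially $1$. The estimate of level $i$ is
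\[h_i=\frac1R\sum_{j=1}^R\mu_{i,j}\,y_{i,j}.\]
The algorithm appears in Figure~\ref{fig:alg}. It uses three subroutines.
\begin{itemize}
\item $\Coin(a)$ returns heads with probability $1/(1+e^{-\Lambda a/\alpha})$.
\item $\Step(i,s)$ replaces each $\mu_{i,j}$ by the point of $[0,2]$ nearest to $\mu_{i,j}+s\,y_{i,j}$. If $i>J$, it then gives the step $s$ to each learner of level $i$.
\item $\Charge(i)$ does nothing if $i\le J$. Otherwise it increments a counter of level $i$. When the counter reaches $Q$, it is reset and the panel is replaced by $R$ fresh seeds, with new learners and multipliers $1$.
\end{itemize}

\begin{figure}[htb]
\begin{mdframed}
\textbf{Algorithm}: Initialize $W=0$, and pass every stream update to every seed. To compare $f(\bx)$ with a threshold $\tau$:
\begin{enumerate}
\item For $i=1,\ldots,H$ and $\sigma\in\{-1,+1\}$ in turn, flip $\Coin\bigl(\sigma(h_{i-1}-h_i)-2\alpha\bigr)$. Stop at the first heads, which is called an \emph{alarm at level $i$}, and do the following.
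\begin{enumerate}
\item Run $\Step(i,\sigma\eta)$. If $i\ge2$, also run $\Step(i-1,-\sigma\eta/2)$.
\item Add $2^{-i}$ to $W$. If $W\ge W_0$, abort and output $0$ from now on.
\item Run $\Charge(i)$ and $\Charge(i-1)$, and start item 1 again.
\end{enumerate}
\item Once all $2H$ coins come up tails, flip $\Coin(h_H-\tau)$ and run $\Charge(H)$. Report ``above'' on heads and ``below'' on tails.
\end{enumerate}
\end{mdframed}
\caption{One copy of the robust algorithm.}\label{fig:alg}
\end{figure}

\paragraph{Algorithm analysis.}
We may assume that the adversary is deterministic and halts instead of making a query outside $\calK$. Let $N_i$ be the number of alarms at level $i$, with $N_{H+1}=0$. In every execution,
\begin{equation}\label{eq:W}
W=\sum_{i=1}^H2^{-i}N_i\le W_0+1,\qquad\text{and so}\qquad N_i+N_{i+1}\le2^{i+1}(W_0+1).
\end{equation}
In particular, at most $Z=(2H+1)\bigl(T+2^H(W_0+1)\bigr)=\poly(n)$ coins are flipped.

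A coin \emph{involves} a panel if the estimate of that panel appears in its argument. We often single out one panel and \emph{fix the outside randomness}. This means fixing the seeds of all other panels, present and future, and a sequence of uniform random numbers that decide the coins not involving the panel. The execution, including the stream and all steps, is then determined by the string $\pi$ of outcomes of the coins that involve the panel. Given a prefix of $\pi$, changing one seed of the panel changes its estimate by at most $4/R$. It therefore changes the log-odds of the next coin by at most
\[\xi=\frac{4\Lambda}{\alpha R}\le\frac{4\alpha}{C_3\Lambda\sqrt\kappa}.\]

The first lemma shows that the dependence on a seed is governed by the number of heads. It is a special case of the target-charging principle of Cohen and Lyu~\cite{CL23}. We prove the form that we need.

\begin{lemma}\label{lem:coins}
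Let $P$ and $P'$ be two laws for a bounded sequence of coin flips with a common stopping rule, under which at most $q$ heads can occur. Suppose that after every prefix the log-odds of the next flip under $P$ and $P'$ differ by at most $\xi$. Let $L=P'(\pi)/P(\pi)$. Then for $1\le\lambda\le1/(8\xi)$,
\[\E_{\pi\sim P}\,L^{1+\lambda}\le e^{8q\lambda^2\xi^2}.\]
\end{lemma}
\begin{proof}
Let $b=8\lambda^2\xi^2\le\lambda\xi$ and $\Phi(a)=\ln(1+e^a)$. Consider one flip $o\in\{0,1\}$ with log-odds $a$ under $P'$ and $a-\delta$ under $P$, where $|\delta|\le\xi$. Then
\[\ln\E_{o\sim P'}\Bigl[\Bigl(\frac{P'(o)}{P(o)}\Bigr)^{\lambda}e^{-bo}\Bigr]=\Phi(a+\lambda\delta-b)-(1+\lambda)\Phi(a)+\lambda\Phi(a-\delta).\]
Within distance $1$ of $a$ we have $\Phi''\le\Phi'\le e\,\Phi'(a)$. By Taylor's theorem, the right side is at most
\[\Phi'(a)\Bigl(-b+\frac e2\bigl((\lambda\delta-b)^2+\lambda\delta^2\bigr)\Bigr)\le\Phi'(a)\Bigl(-8+\frac{5e}2\Bigr)\lambda^2\xi^2\le0.\]
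Multiplying over the flips gives $\E_{P'}[L^\lambda e^{-b\cdot\#\text{heads}}]\le1$. Hence $\E_PL^{1+\lambda}=\E_{P'}L^\lambda\le e^{bq}$.
\end{proof}

By \eqref{eq:W}, the panel of a level $1\le i\le J$ is involved in at most $q_i=2^{i+1}(W_0+1)$ heads. A panel of a level $i>J$ is involved in at most $q_i=Q$ heads. In both cases $q_i=O(\kappa/\alpha^2)$, so for large $C_3$,
\begin{equation}\label{eq:xi}
8q_i\Lambda^2\xi^2\le1,\qquad\Lambda\xi\le\frac18,\qquad16J(W_0+1)\xi^2\le\frac{\alpha^2}4.
\end{equation}

Next we show that a panel satisfies a regret bound on the adaptive stream. Let $\kappa_i=0$ for $i\le J$ and $\kappa_i=\kappa$ for $i>J$.

\begin{lemma}[Regret of a panel]\label{lem:panel}
Condition on the execution up to the creation of a panel at level $i\ge1$. Let $s_1,s_2,\ldots$ be the steps that the panel receives, and let $\bx_t$ and $h^{(t)}$ be the frequency vector and the panel's estimate just before step $t$. Then
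\[\E\sum_ts_t\bigl(f(\bx_t)-h^{(t)}\bigr)\le\kappa_i+8q_i\xi^2+\E\Bigl[\frac32\sum_ts_t^2+\gamma\sum_t|s_t|\Bigr]+eZ2^{-\Lambda}.\]
\end{lemma}
\begin{proof}
Fix the outside randomness. Consider one seed $r$ of the panel, with predictions $y_t$ and multipliers $\mu_t$. By averaging over the panel, it suffices to prove the bound with $\mu_ty_t$ in place of $h^{(t)}$.

Draw an independent seed $r'$. Let $P$ be the law of $\pi$ given the seeds of the panel, let $P'$ be its law when $r$ is replaced by $r'$, and let $L=P'(\pi)/P(\pi)$. We have $\E L=1$ and $(L-2)_+\le2^{-\Lambda}L^{1+\Lambda}$. So Lemma~\ref{lem:coins} with $\lambda=1$ and $\lambda=\Lambda$, together with \eqref{eq:xi}, gives
\begin{equation}\label{eq:L}
\E(L-1)^2\le e^{8q_i\xi^2}-1\le16q_i\xi^2,\qquad\E(L-2)_+\le e2^{-\Lambda}.
\end{equation}

Let $X(\pi,r)=\sum_ts_ty_t$, so that $|X|\le Z$. Fact~\ref{fact:online}(a) holds for all comparators at once, so we may apply it to the multiplier with $u=\min\{L,2\}$. This gives
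\begin{equation}\label{eq:mult}
\sum_ts_t\mu_ty_t\ge L\,X(\pi,r)-Z(L-2)_+-\frac12(L-1)^2-\frac12\sum_ts_t^2.
\end{equation}

The expectation of $L\,X(\pi,r)$ equals the expectation of $X(\pi,r)$ when $\pi$ is drawn from $P'$. In that experiment $\pi$ is independent of $r$. Its marginal law is that of the real execution, because $r'$ is distributed as $r$. For each value of $\pi$ the stream and the steps are fixed, so Definition~\ref{def:learn} applies to $r$. Therefore
\[\E[L\,X(\pi,r)]\ge\E\Bigl[\sum_ts_tf(\bx_t)-\sum_ts_t^2-\gamma\sum_t|s_t|\Bigr]-\kappa_i,\]
where for $i\le J$ we use only the bias of the direct estimator. Taking expectations in \eqref{eq:mult} and applying \eqref{eq:L} proves the lemma.
\end{proof}

Call an execution \emph{good} if two conditions hold. First, no call $\Coin(a)$ returns heads with $a\le-\alpha$ or tails with $a\ge\alpha$. Second, $|h_0-f(\bx)|\le\alpha/2$ at every query that is processed.

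\begin{lemma}\label{lem:good}
The execution is good except with negligible probability.
\end{lemma}
\begin{proof}
The first condition fails with probability at most $Ze^{-\Lambda}$. For the second we count computation paths as in~\cite{BJWY22}. Fix the outside randomness for the panel of level $0$. The execution is determined by the positions of at most $2(W_0+1)$ heads among at most $Z$ coins. So every query vector belongs to a set of at most $T(Z+1)^{2(W_0+1)}=\poly(n)$ vectors that does not depend on the seeds of level $0$. The multipliers of level $0$ never change. For each vector in the set, Hoeffding's inequality gives $|h_0-f(\bx)|\le\alpha/4+\gamma$ except with probability $2e^{-R\alpha^2/32}\le2e^{-C_3\Lambda^2/32}$. A union bound finishes the proof.
\end{proof}

We now bound the number of alarms by comparing two estimates of the total regret.

\begin{lemma}[Bounded alarms]\label{lem:alarms}
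The final value of $W$ satisfies $\E W\le200$.
\end{lemma}
\begin{proof}
Let $\Psi$ be the sum of $2^{-i}s\,(f(\bx)-h_i)$ over all calls $\Step(i,s)$, where $h_i$ is taken just before the call. An alarm at a level $i\ge2$ contributes
\[2^{-i}\sigma\eta\,(f(\bx)-h_i)-2^{-(i-1)}\frac{\sigma\eta}2(f(\bx)-h_{i-1})=2^{-i}\eta\,\sigma(h_{i-1}-h_i).\]
An alarm at level $1$ contributes the same expression plus $2^{-1}\eta\,\sigma(f(\bx)-h_0)$. In a good execution every alarm has $\sigma(h_{i-1}-h_i)>\alpha$, so $\Psi\ge\eta\alpha W/2=\alpha^2W/40$. In every execution, $|\Psi|\le4\eta W=O(1)$. By Lemma~\ref{lem:good},
\begin{equation}\label{eq:lower}
\E\Psi\ge\frac{\alpha^2}{40}\,\E W-\frac{\alpha^2}8.
\end{equation}

For an upper bound, we sum Lemma~\ref{lem:panel} over all panels, with weight $2^{-i}$ at level $i$. Summing over calls to $\Step$, we have $\sum2^{-i}s^2\le\frac32\eta^2W$ and $\sum2^{-i}|s|\le2\eta W$. So the terms that depend on the steps add up to at most
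\[\Bigl(\frac94\eta^2+2\gamma\eta\Bigr)\E W\le\frac{17\alpha^2}{1600}\,\E W.\]
Each level $i\le J$ has one panel, and $\sum_{i=1}^J2^{-i}\cdot8q_i\xi^2\le\alpha^2/4$ by \eqref{eq:xi}. At a level $i>J$, each panel has $\kappa_i+8q_i\xi^2\le2\kappa$. The number of panels there is at most $1+(N_i+N_{i+1})/Q$, plus $T/Q$ if $i=H$. Since $2^{-H}T\le1$, these levels add at most
\[2\kappa\Bigl(2^{-J}+\frac{3\,\E W+1}Q\Bigr)\le\alpha^2+\frac{\alpha^2}{200}\,\E W+\frac{\alpha^2}{600}.\]
There are $\poly(n)$ panels in total, so the terms $eZ2^{-\Lambda}$ add at most $\alpha^2/8$ for large $C_2$. Altogether,
\[\E\Psi\le\frac{\alpha^2}{64}\,\E W+1.4\,\alpha^2.\]
Comparing with \eqref{eq:lower} gives $\frac3{320}\E W\le1.6$, and so $\E W\le200$.
\end{proof}

\thmtransfer*
\begin{proof}
By Markov's inequality and Lemmas~\ref{lem:good} and~\ref{lem:alarms}, with probability at least $9/10$ the execution is good and does not abort. In that case, whenever item 2 is reached we have $|h_{i-1}-h_i|\le3\alpha$ for all $i$, and hence $|h_H-f(\bx)|\le(3H+1)\alpha$. Every comparison is then correct unless $|f(\bx)-\tau|\le(3H+2)\alpha$. The binary search thus has error at most $(3H+3)\alpha\le\eps$.

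To reduce the failure probability, we run $K=O(\log n)$ independent copies and output the median. The analysis is the product argument for independent games; see, e.g., \cite{MPR07}. Let the adversary see the answers of all copies. For a transcript $\omega$ of one copy, let $v(\omega)$ be the largest conditional probability, over all continuations by an adversary, that the copy errs at some past or future query. Initially $v\le1/10$. Given the joint transcript, the states of the copies are independent, and each has its conditional law given its own transcript $\omega_j$. Hence $\prod_j(1+8v(\omega_j))$ is a supermartingale. If $N$ copies ever err, then $\E\,9^N\le1.8^K$, and so $\Pr[N\ge K/2]\le0.6^K$.

\paragraph{Space complexity.}
At any time we hold $K(H+1)R=\tO(\sqrt\kappa/\eps^2)$ seeds, and each uses $S+O(\log n)$ bits.
\end{proof}

\section{\texorpdfstring{$F_p$}{Fp} Algorithm for \texorpdfstring{$p\le2$}{p at most 2}}\label{sec:small}
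We now construct learnable estimators with $\kappa=1$ and prove Theorem~\ref{thm:neg}. To keep seeds short we use Nisan's generator, as in~\cite{Ind06}. The next fact holds because an inner product is computed by a read-once branching program of polynomial width.

\begin{fact}[\cite{Nis92}]\label{fact:nisan}
Let $\rho\in\Z^n$ have i.i.d.\ polynomially bounded entries, each sampled from $O(\log n)$ random bits in $\polylog(n)$ space. There is a generator with a seed of $O(\log^2n)$ bits, any entry of whose output can be computed in $\polylog(n)$ space, such that for each fixed polynomially bounded $\bv\in\Z^n$, replacing $\rho$ by the output changes the law of $\langle\rho,\bv\rangle$ by a negligible total variation distance.
\end{fact}

\begin{lemma}\label{lem:phase}
Let $g$ be tame and of negative type, let $G(\bx)=\sum_ig(x_i)$, and let $0<t\le\poly(n)$. On the set of polynomially bounded vectors, $e^{-tG}$ has a $(\polylog(n),1,\gamma)$-learnable estimator with negligible $\gamma$.
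\end{lemma}
\begin{proof}
Let $M$ be a large polynomial in $n$. For $a\in\{0,\ldots,2M-1\}$, define
\[\nu(a)=\frac1{2M}\sum_{|y|<M}\Bigl(1-\frac{|y|}M\Bigr)e^{-tg(y)}e^{-\ii\pi ay/M}=\frac1{2M^2}\sum_{b,b'=1}^Me^{-tg(b-b')}e^{-\ii\pi a(b-b')/M}.\]
The second expression is nonnegative because $e^{-tg}$ is positive definite. By Fourier inversion, $\nu$ is a probability distribution, and $\E_{a\sim\nu}e^{\ii\pi ay/M}=(1-|y|/M)e^{-tg(y)}$ for $|y|<M$. We can sample from $\nu$ with negligible error in $\polylog(n)$ space by recomputing its partial sums.

Let $\rho$ have independent entries with law $\nu$, and let $\chi(\bv)=e^{\ii\pi\langle\rho,\bv\rangle/M}$. Then $|\E\chi(\bx)-e^{-tG(\bx)}|\le\|\bx\|_1/M$, which is negligible. This remains true when $\rho$ is generated by Fact~\ref{fact:nisan}. The direct estimator is $\Real\chi(\bx)$.

A learner started at $\bz$ maintains $\chi(\bq)$ for $\bq=\bx-\bz$, and a point $w$ of the complex unit disc, initially $0$. It predicts $\Real(w\chi(\bq))$. On a step $s$, it projects $w+s\,\overline{\chi(\bq)}$ onto the disc. Fact~\ref{fact:online}(a) with $u=\chi(\bz)$ gives, for every seed,
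\[\sum_js_j\bigl(\Real\chi(\bx_j)-y_j\bigr)\le\frac12+\frac12\sum_js_j^2.\]
Taking expectations gives \eqref{eq:regret}.
\end{proof}

\thmneg*
\begin{proof}
If $\eps<n^{-1/2}$ we store $\bx$. Otherwise, a nonzero $G(\bx)$ lies in $[1/\poly(n),\poly(n)]$, so there is a set of $O(\log n)$ powers of two that always contains some $t$ with $tG(\bx)\in[1/2,1]$. For each $t$ in this set, we use Theorem~\ref{thm:transfer} and Lemma~\ref{lem:phase} to maintain an estimate $E_t$ of $e^{-tG(\bx)}$ with additive error $\eps/100$. Each instance is robust against the adversary combined with the other instances, so all of them succeed with high probability.

If $G(\bx)=0$, no $E_t$ lies in $[1/3,2/3]$, and we output $0$. Otherwise some $E_t$ does. For any such $t$ we have $tG(\bx)\ge1/3$ and $|\ln(1/E_t)-tG(\bx)|\le\eps/30$. We output $\ln(1/E_t)/t$, which has relative error at most $\eps/10$.
\end{proof}

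\paragraph{Applications.}
By theorems of Schoenberg~\cite{Sch38}, $|y|^p$ has negative type for $0<p\le2$, and so does $b(y^2)$ for every Bernstein function $b$ with $b(0)=0$. The function $g(y)=\mathbf1[y\ne0]$ has negative type because $e^{-tg(y)}=e^{-t}+(1-e^{-t})\mathbf1[y=0]$. This proves Theorem~\ref{thm:main} for $p\le2$.

If $g$ is even, vanishes at $0$, and is continuous, concave, and nondecreasing on $[0,\infty)$, then $e^{-tg}$ is convex and nonincreasing there. So $g$ has negative type by P\'olya's criterion. This gives entropy estimation.

\begin{corollary}
The entropy of the distribution $(|x_i|/F_1(\bx))_{i\in[n]}$ can be robustly estimated to additive error $\eps$, whenever $\bx\ne\mathbf0$, in $\tO(\eps^{-2})$ bits of space.
\end{corollary}
\begin{proof}
Let $M=\poly(n)$ bound all $|x_i|$. Let $g(y)=|y|\ln(eM/|y|)$ for $|y|\le M$, and $g(y)=M$ otherwise. This function is concave and nondecreasing in $|y|$. The entropy equals $G(\bx)/F_1(\bx)+\ln(F_1(\bx)/(eM))$, and $G(\bx)/F_1(\bx)=O(\log n)$. It therefore suffices to estimate $G$ and $F_1$ with relative error $\Theta(\eps/\log n)$.
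\end{proof}

\section{\texorpdfstring{$F_p$}{Fp} Algorithm for \texorpdfstring{$p>2$}{p greater than 2}}\label{sec:large}
Fix $p>2$ and let $V=n^{1-2/p}$, so that $\|\bv\|_2^2\le V\|\bv\|_p^2$ for all $\bv\in\R^n$. Constants may depend on $p$. We assume that $n^{-1/p}\le\eps\le1/144$, since for smaller $\eps$ we can afford to store $\bx$. In particular,
\begin{equation}\label{eq:V}
V\eps^{p/2-1}\ge1.
\end{equation}

We first solve a promise problem. We are given a power of two $1\le\Gamma\le\poly(n)$, and queries are made only when $\|\bx\|_p\le\Gamma$. We divide all vectors by $\Gamma$, so that $\calK$ is the set of possible frequency vectors with $\|\bx\|_p\le1$. The goal is to estimate $F_p(\bx)$ with additive error $\tO(\eps)$.

Let $k=\lceil C\log n\rceil$ for a large constant $C$, and let
\[\psi(u)=\sin^{2k}(u/2)=\sum_{|j|\le k}\hat\psi_je^{\ii ju},\qquad G_\omega(\bv)=\sum_{i=1}^n\psi(\omega v_i),\qquad c_\psi=\int_0^\infty\psi(u)u^{-p-1}\,du.\]
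Since $\psi(u)=4^{-k}(2-e^{\ii u}-e^{-\ii u})^k$, the coefficients are real and symmetric, with $\sum_j\hat\psi_j=0$ and $\sum_j|\hat\psi_j|=1$. The integral $c_\psi$ is finite because $2k>p$. It is $\Omega(k^{-1/2})$ because $\psi\ge3/4$ within distance $k^{-1/2}$ of $\pi$. A change of variables in each coordinate gives
\[c_\psi F_p(\bx)=\int_0^\infty G_\omega(\bx)\,\omega^{-p-1}\,d\omega.\]
The range $\omega>n$ contributes at most $n^{1-p}\le\eps$. We split the rest at $\omega_0=\eps^{-1/2}$:
\[f_{\rm heavy}(\bx)=\int_0^{\omega_0}G_\omega(\bx)\,\omega^{-p-1}\,d\omega,\qquad f_{\rm light}(\bx)=\int_{\omega_0}^nG_\omega(\bx)\,\omega^{-p-1}\,d\omega.\]

\subsection{Heavy Coordinates}
\begin{lemma}\label{lem:heavy}
On $\calK$, the function $f_{\rm heavy}$ can be robustly estimated with additive error $O(k^2\eps)$ in $\tO(V/\eps^2)$ bits.
\end{lemma}
\begin{proof}
Run the robust $F_2$ algorithm of Section~\ref{sec:small} with relative error $\eps/\sqrt V$. It lets us estimate $\langle\bx,\bv\rangle$ for any stored vector $\bv\ne\mathbf0$, as follows. Let $\bar\bv=\sqrt V\bv/\|\bv\|_2$. By inserting and then deleting $\pm\bar\bv$, we estimate $\|\bx\pm\bar\bv\|_2^2$. Both values are at most $4V$, and their difference is $4\langle\bx,\bar\bv\rangle$. This gives $\langle\bx,\bv\rangle$ within $2\eps\|\bv\|_2$. To keep the updates integral, we scale the stream by a large polynomial and round $\bar\bv$. The error is then at most $3\eps\|\bv\|_2$. The extra updates form part of an adaptive stream of polynomial length.

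At a query, we first obtain estimates $\hat x_i$ with $|\hat x_i-x_i|\le3\eps\le\sqrt\eps/4$, one coordinate at a time. We keep those in $I=\{i:|\hat x_i|\ge\sqrt\eps/2\}$. Then $|x_i|\ge\sqrt\eps/4$ for $i\in I$, and $|x_i|\le\sqrt\eps$ for $i\notin I$. So $|I|=O(\eps^{-p/2})$, which is $O(V/\eps)$ by \eqref{eq:V}.

Write $f_{\rm heavy}(\bx)=\sum_i\phi(x_i)$, where $\phi(y)=\int_0^{\omega_0}\psi(\omega y)\omega^{-p-1}d\omega$. Since $\psi(u)\le(u/2)^{2k}$, we have $\phi(x_i)\le4^{-k}$ for $i\notin I$, so these coordinates are negligible. Both $|\psi'(u)|$ and $|\psi''(u)|$ are at most $k^2\min\{1,|u|\}^{2k-2}$. Differentiating under the integral, substituting $u=\omega|y|$, and using $p>2$, we get
\[|\phi'(y)|=O(k^2|y|^{p-1}),\qquad|\phi''(y)|=O(k^2|y|^{p-2}).\]
For $i\in I$, every point between $x_i$ and $\hat x_i$ has magnitude at most $2|x_i|$. Hence
\[\bigl|\phi(x_i)-\phi(\hat x_i)-\phi'(\hat x_i)(x_i-\hat x_i)\bigr|=O(k^2\eps^2|x_i|^{p-2})=O(k^2\eps|x_i|^p),\]
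and these errors sum to $O(k^2\eps)$. In the sum of the linear approximations, the only unknown term is $\langle\bx,\bv\rangle$, where $v_i=\phi'(\hat x_i)$ on $I$ and $v_i=0$ elsewhere. Since $2p-2\ge p$, we have $\|\bv\|_2=O(k^2)$. One more inner product estimate therefore gives this term within $O(k^2\eps)$.
\end{proof}

\subsection{Light Coordinates}
\paragraph{The estimator.}
We need a rule for numerical differentiation. Let $\tau_l=(1-\cos(\pi l/k))/2$ for $0\le l\le k$, and let $\lambda_l$ be the derivative at $0$ of the $l$-th Lagrange basis polynomial for these nodes. Then $\sum_l\lambda_lP(\tau_l)=P'(0)$ for every polynomial $P$ of degree at most $k$. The product formula for the basis shows that $\lambda_l$ has sign $(-1)^{l-1}$. Applying the rule to the Chebyshev polynomial $P(\tau)=T_k(1-2\tau)$, which has $P(\tau_l)=(-1)^l$ and $P'(0)=-2k^2$, gives $\sum_l|\lambda_l|=2k^2$. Applying it to the Taylor polynomial of $\tau\mapsto e^{-\tau y}$ gives
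\begin{equation}\label{eq:diff}
\Bigl|\sum_l\lambda_le^{-\tau_ly}+y\Bigr|\le\frac{2k^2}{(k+1)!}\qquad\text{for }0\le y\le1.
\end{equation}

A seed is drawn as follows.
\begin{enumerate}
\item Choose $\omega\in[\omega_0,n]$ with $\ln\omega$ uniform. Set $B=\lceil k^4V\omega^{2-p}\rceil$ and $\beta=\omega^{-p}/B$, so that
\begin{equation}\label{eq:rate}
\beta\omega^2V\le k^{-4}.
\end{equation}
\item Choose $l$ with probability $|\lambda_l|/(2k^2)$, and let $\sigma$ be the sign of $\lambda_l$.
\item For each \emph{bucket} $b\in[B]$, independently choose $\rho_b\in\Z^n$. Its entries are independent, and each is the difference of two independent Poisson variables with mean $\tau_l\beta/2$.
\end{enumerate}
Define
\[\theta_b(\bv)=\omega\langle\rho_b,\bv\rangle,\qquad U(\bv)=\sum_{b=1}^B\psi(\theta_b(\bv)).\]

The probability estimates below use only the law of $\theta_b(\bv)$ for one fixed $\bv$ at a time, and the independence of the buckets given $\omega$ and $l$. So, at negligible cost, we may discretize the Poisson variables and generate each $\rho_b$ from its own seed by Fact~\ref{fact:nisan}. We may also restrict $\omega$ to a fine grid, since $\omega^{-p}G_\omega(\bx)$ is $\poly(n)$-Lipschitz in $\omega$. Each bucket then takes $\polylog(n)$ bits.

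The next lemma shows that the signs $\sigma$ cancel the effect of collisions within a bucket.

\begin{lemma}\label{lem:mean}
Fix $\omega$ and $\bv$ with $\|\bv\|_p\le2$. Up to a negligible error, $\E[\sigma U(\bv)\mid\omega]=\omega^{-p}G_\omega(\bv)/(2k^2)$.
\end{lemma}
\begin{proof}
Let $D_j=\sum_i(1-\cos(j\omega v_i))$. Given $l$, we have $\E\,e^{\ii j\theta_b(\bv)}=e^{-\tau_l\beta D_j}$. For $|j|\le k$, inequality \eqref{eq:rate} gives $\beta D_j\le2\beta k^2\omega^2V\le1$. By \eqref{eq:diff}, up to a negligible error,
\[2k^2\,\E[\sigma U(\bv)\mid\omega]=B\sum_j\hat\psi_j\sum_l\lambda_le^{-\tau_l\beta D_j}=-B\beta\sum_j\hat\psi_jD_j.\]
Finally $B\beta=\omega^{-p}$, and $-\sum_j\hat\psi_jD_j=G_\omega(\bv)$ because $\sum_j\hat\psi_j=0$.
\end{proof}

Call bucket $b$ \emph{active} for $\bv$ if $|\theta_b(\bv)|>1/k$, and let $A=\lceil k^{2p+1}\rceil$.

\begin{lemma}[Few active buckets]\label{lem:active}
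Fix $\omega$, $l$, and $\bv$ with $\|\bv\|_p\le2$. With probability at least $1-2^{-A}$, at most $A$ buckets are active for $\bv$.
\end{lemma}
\begin{proof}
At most $(2k^2\omega)^p$ coordinates satisfy $\omega|v_i|>k^{-2}$. The probability that $\rho_b$ is nonzero on one of them is at most $\beta(2k^2\omega)^p=(2k^2)^p/B$. Let $\theta^\circ$ be the contribution of the other coordinates to $\theta_b(\bv)$. Using $\cosh y-1\le y^2$ for $|y|\le1$, and then \eqref{eq:rate},
\[\E\,e^{\pm k^2\theta^\circ}\le\exp\bigl(\beta k^4\omega^2\|\bv\|_2^2\bigr)\le e^4.\]
Hence $\Pr[|\theta^\circ|>1/k]\le2e^{4-k}$. The expected number of active buckets is therefore at most $(2k^2)^p+1\le A/6$. The buckets are independent, so a Chernoff bound completes the proof.
\end{proof}

Learning all of $\bz$ would need a regret constant that grows with $B$. The next lemma lets the learner ignore the small coordinates of $\bz$.

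\begin{lemma}[Truncation]\label{lem:trunc}
Fix $\omega\ge1$ and $\bx,\bz\in\calK$. Let $\tilde\bz$ be obtained from $\bz$ by zeroing the coordinates of magnitude less than $\eps/\omega$, and let $\tilde\bx=\tilde\bz+(\bx-\bz)$. Then
\[\|\tilde\bx\|_p\le2,\qquad\|\tilde\bz\|_2^2\le(\eps/\omega)^{2-p},\qquad\omega^{-p}\,|G_\omega(\tilde\bx)-G_\omega(\bx)|=O(k\eps).\]
\end{lemma}
\begin{proof}
The first bound follows from $\|\bz-\tilde\bz\|_p\le1$, and the second from $\tilde z_i^2\le(\eps/\omega)^{2-p}|z_i|^p$. For the third, note that $\omega|\tilde x_i-x_i|\le\eps$ for all $i$. At most $(2\omega)^p$ coordinates have $\omega|x_i|>1/2$, and each changes $G_\omega$ by at most $k\eps$, because $|\psi'|\le k$. For every other coordinate, both $\psi(\omega x_i)$ and $\psi(\omega\tilde x_i)$ are at most $4^{-k}$.
\end{proof}

\paragraph{The learner.}
Let $A'=2(2k+1)A$ and $M=A+A'$. We learn the normalized function
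\[f(\bx)=\frac{\E_\omega[\omega^{-p}G_\omega(\bx)]}{2k^2M}=\frac{f_{\rm light}(\bx)}{2k^2M\ln(n/\omega_0)}.\]
The learner works with complex vectors indexed by pairs $(b,j)$, where $b\in[B]$ and $|j|\le k$. We view them as real vectors of dimension $d=2B(2k+1)$, and write $[c,w]=\Real\sum_{b,j}c_{b,j}w_{b,j}$.

The learner maintains $\theta_b(\bq)$ for every $b$, where $\bq=\bx-\bz$. So it knows the set $\calA$ of buckets that are active for $\bq$, and the coefficients $c_{b,j}=\hat\psi_je^{\ii j\theta_b(\bq)}$. Split $c=c'+c''$, where $c'$ is supported on the buckets in $\calA$ and $c''$ on the others. The learner stores two vectors.
\begin{itemize}
\item The vector $w'$ has every entry in the unit disc and starts at the all-ones vector $\mathbf1$. It is trained as in Fact~\ref{fact:online}(a).
\item The vector $w''$ lies in the $\ell_1$ ball of radius $A'$ in $\R^d$. It is trained as in Fact~\ref{fact:online}(b) on the $2d$ vertices of that ball.
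\end{itemize}
If $|\calA|>A$, the learner predicts $0$ and ignores any step. Otherwise it predicts
\[y=\frac\sigma M\bigl([c',w']+[c'',w'']\bigr).\]
On a step $s$, it trains $w'$ with the linear functional $(s\sigma/M)[c',\cdot\,]$ and $w''$ with the linear functional $(s\sigma/M)[c'',\cdot\,]$.

\begin{lemma}\label{lem:light}
The function $f$ has an $(S,\kappa,\gamma)$-learnable estimator with
\[S=\tO(V\eps^{p/2-1}),\qquad\kappa=O(k^3\eps^{2-p}),\qquad\gamma=O(\eps/k^2).\]
\end{lemma}
\begin{proof}
Since $\omega\ge\eps^{-1/2}$, inequality \eqref{eq:V} gives $B\le2k^4V\eps^{p/2-1}$. We store $\polylog(n)$ bits per bucket, which gives $S$.

The direct estimator is $\sigma U(\bx)/M$, clipped to $[-1,1]$. An inactive bucket contributes at most $(2k)^{-2k}$ to $U$. So by Lemma~\ref{lem:active}, $U(\bx)\le A+1\le M$ except with probability $2^{-A}$. As $U\le B$ always, Lemma~\ref{lem:mean} shows that the bias is negligible.

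We turn to the learner. When $|\calA|\le A$, we have $\|c'\|_2\le\|c'\|_1\le A$ and $\|c''\|_\infty\le1$. Hence $|y|\le1$. Moreover, the first functional has Euclidean norm at most $|s|$, and the second has magnitude at most $|s|$ on every vertex.

Fix a stream, a starting vector $\bz$, and steps $s_t$ given at vectors $\bx_t$. Write $\calA_t,c'_t,c''_t$ for the learner's quantities at step $t$. Given $\omega$, define $\tilde\bz$ and $\tilde\bx_t$ as in Lemma~\ref{lem:trunc}, and let $\calA_*$ be the set of buckets that are active for $\tilde\bz$. We use the comparators
\[u'_{b,j}=e^{\ii j\theta_b(\tilde\bz)},\qquad u''_{b,j}=\mathbf1[b\in\calA_*]\,e^{\ii j\theta_b(\tilde\bz)},\]
which do not depend on $t$. Since $\theta_b(\tilde\bx_t)=\theta_b(\tilde\bz)+\theta_b(\bx_t-\bz)$,
\[[c'_t,u']+[c''_t,u'']=\sum_{b\in\calA_t\cup\calA_*}\psi(\theta_b(\tilde\bx_t)).\]
Every other bucket has $|\theta_b(\tilde\bx_t)|\le2/k$, so this sum is within $Bk^{-2k}$ of $U(\tilde\bx_t)$.

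Suppose that $|\calA_*|\le A$. Then $u''$ lies in the $\ell_1$ ball of radius $A'$. Adding the two bounds of Fact~\ref{fact:online} gives
\begin{equation}\label{eq:two}
\sum_{t:\,|\calA_t|\le A}s_t\Bigl(\frac{\sigma U(\tilde\bx_t)}M-y_t\Bigr)\le\frac12\|u'-\mathbf1\|_2^2+\ln(2d)+\sum_ts_t^2+Bk^{-2k}\sum_t|s_t|.
\end{equation}
By Lemma~\ref{lem:active}, each of the events $|\calA_*|>A$ and $|\calA_t|>A$ has probability at most $2^{-A}$. Term $t$ always has magnitude at most $(B+1)|s_t|$. So \eqref{eq:two} holds in expectation with the sum taken over all $t$, up to a negligible multiple of $\sum_t|s_t|$.

By Lemmas~\ref{lem:mean} and~\ref{lem:trunc}, applied for each $\omega$, the expectation of $\sigma U(\tilde\bx_t)/M$ is within $O(\eps/(kM))=O(\eps/k^2)$ of $f(\bx_t)$. This gives $\gamma$. Finally, $|e^{\ii j\theta}-1|^2\le j^2\min\{\theta^2,4\}$, and the entries of $\rho_b$ have mean zero and variance at most $\beta$. Hence, up to a negligible error,
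\[\E\bigl[\|u'-\mathbf1\|_2^2\bigm|\omega\bigr]\le3k^3B\beta\omega^2\|\tilde\bz\|_2^2\le3k^3\omega^{2-p}(\eps/\omega)^{2-p}=3k^3\eps^{2-p}.\]
Together with $\ln(2d)=O(k)$, this gives $\kappa$.
\end{proof}

It remains to combine the two ranges and remove the promise.

\thmmain*
\begin{proof}
The case $p\le2$ was proved in Section~\ref{sec:small}, so let $p>2$. By Theorem~\ref{thm:transfer} and Lemma~\ref{lem:light}, we can robustly estimate $f$ within $\eps$, and hence $f_{\rm light}$ within $\tO(\eps)$, in space
\[\tO\Bigl(\frac{S\sqrt\kappa}{\eps^2}\Bigr)=\tO\Bigl(\frac{V\eps^{p/2-1}\cdot\eps^{1-p/2}}{\eps^2}\Bigr)=\tO\Bigl(\frac V{\eps^2}\Bigr).\]
We add the estimate from Lemma~\ref{lem:heavy} and divide by $c_\psi$. After shrinking $\eps$ by a polylogarithmic factor, we obtain an algorithm $\mathsf{Est}_\Gamma$ that uses $\tO(V/\eps^2)$ bits. It estimates $F_p(\bx)/\Gamma^p$ within $2^{-p}\eps/8$, provided that it is queried only when $\|\bx\|_p\le\Gamma$.

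Run $\mathsf{Est}_\Gamma$ for every power of two $\Gamma$ from $1$ up to a polynomial bound on $\|\bx\|_p$. After each update, query these algorithms in decreasing order of $\Gamma$. If the answer $E$ is at most $2^{-p}/2$, then $\|\bx\|_p\le\Gamma/2$. The promise for the next algorithm then holds, and we continue. If $E>2^{-p}/2$, we stop and output $\Gamma^pE$, which has relative error at most $\eps/3$. If we pass $\Gamma=1$ without stopping, then $\bx=\mathbf0$ and we output $0$.

All promises hold until some $\mathsf{Est}_\Gamma$ first errs. Each robust subroutine faces an adaptive stream of polynomial length, generated by the adversary together with the other subroutines. A union bound over the $O(\log n)$ subroutines shows that, with high probability, none of them errs. The total space is $\tO(\eps^{-2}n^{1-2/p})$.
\end{proof}

\end{document}
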